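\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\def\Ham{\operatorname{Ham}}
\def\Diff{\operatorname{Diff}}
\def\Vol{\operatorname{Vol}}
\def\Int{\operatorname{Int}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\cov{\operatorname{cov}}
\def\id{\operatorname{id}}
\def\B{\operatorname{B}}
\def\eps{\varepsilon}
\def\RR{\mathbb{R}}
\def\CP{\mathbb{CP}}
\def\RP{\mathbb{RP}}
\def\cI{\mathcal{I}}
\newcommand{\step}[1]{\bigskip\noindent{\bf #1}\par\smallskip\noindent\ignorespaces}

\begin{document}

\title{An $h$-principle for triple intersections in symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Three or more closed subsets of a closed connected symplectic manifold of dimension at least four can be deprived of a common point by Hamiltonian diffeomorphisms whenever smooth topology and volume permit it. The diffeomorphisms can be taken arbitrarily small in Hofer's norm. The same holds for every intersection pattern that allows double points, and the $h$-principle holds in families. As a consequence, three displaceable open sets always suffice to cover the manifold.
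\end{abstract}

\maketitle

\section{Introduction and main results}

\noindent
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge4$. It carries the volume form $\mu=\omega^n/n!$, and we write $\Vol A$ for the measure of a Borel set~$A$. We denote by
\[
\Ham\,\subset\,\Diff_\mu\,\subset\,\Diff
\]
the groups of time-1-maps of Hamiltonian, of volume preserving, and of all smooth isotopies of $M$. The Hofer norm $\|\phi\|$ of $\phi\in\Ham$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the Hamiltonians generating $\phi$.

Much of symplectic topology deals with pairs of sets which can be separated by $\Diff_\mu$ but not by $\Ham$. We consider the same problem for any number of sets.

\medskip
\begin{quote}
{\it For which closed subsets $K_1,\dots,K_N$ of $M$ are there $\phi_1,\dots,\phi_N\in\Ham$ with $\phi_1(K_1)\cap\dots\cap\phi_N(K_N)=\emptyset$?}
\end{quote}
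\medskip

\noindent
We always assume that $\emptyset\ne K_i\ne M$. In terms of complements, the question is whether given open sets can be moved so as to cover $M$. For Darboux balls this is the minimal atlas problem of Rudyak and Schlenk~\cite{RS}.

There are two evident obstructions. First, the problem must be solvable with $\Diff$ in place of $\Ham$. Second, the open sets $M\setminus\phi_i(K_i)$ must cover $M$, and must overlap because $M$ is connected, so that
\begin{equation}\label{e:vol}
\Vol K_1+\dots+\Vol K_N\,<\,(N-1)\Vol M .
\end{equation}
Two examples indicate what is at stake.

\smallskip
1) Give a line in $\CP^n$ area $1$, and let $K\subset\CP^n$ be a closed symplectic ball of capacity $a\in[\frac12,1)$. Any two Hamiltonian images of $K$ meet, by Gromov's two ball theorem~\cite{G1}, although neither obstruction is present when $a^n<\frac12$. We shall see that three Hamiltonian images of $K$ can avoid a common point exactly when $a^n<\frac23$.

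\smallskip
2) A set $U$ is displaceable if $\phi(U)\cap U=\emptyset$ for some $\phi\in\Ham$. For reasons of volume, two displaceable open sets never cover $M$. By \cite[Theorem~3.6]{RS}, there is always a cover by $2n+1$ of them. We shall see that three are enough in every dimension.

\begin{thm}\label{t:1}
For $N\ge3$ the following statements are equivalent.
\begin{itemize}
\item[(i)] There are $\phi_i\in\Ham$ with $\bigcap_i\phi_i(K_i)=\emptyset$.
\item[(ii)] For every $\eps>0$ there are such $\phi_i$ with $\|\phi_i\|<\eps$.
\item[(iii)] There are $g_i\in\Diff_\mu$ with $\bigcap_i g_i(K_i)=\emptyset$.
\item[(iv)] There are $f_i\in\Diff$ with $\bigcap_i f_i(K_i)=\emptyset$, and \eqref{e:vol} holds.
\end{itemize}
\end{thm}

\noindent
{\bf Remarks.}
{\bf 1.} The question above was posed by Dickstein, Ganor, Polterovich and Zapolsky \cite[Question~1.62]{DGPZ}. The implication (iii)\,$\Rightarrow$\,(i) is formulated in the discussion that follows it there, and we know of no earlier proof. They also point out that hard obstructions do exist if the images are required to Poisson commute.

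\smallskip
{\bf 2.} For $N=2$, example 1) shows that (iii) does not imply (i). Neither does (i) imply (ii), since balls have positive displacement energy~\cite{LM}.

\smallskip
{\bf 3.} The theorem reduces the symplectic problem to a smooth one, which in general we do not solve. Sections~\ref{s:var} and~\ref{s:ex} treat cases in which the smooth answer is known.

\medskip
The full result concerns arbitrary intersection patterns and allows parameters. A {\it pattern} is a collection $\Delta$ of subsets of $\{1,\dots,N\}$ which is closed under passing to subsets and {\it contains all subsets with at most two elements}. A tuple $(L_1,\dots,L_N)$ of subsets of $M$ is {\it admissible} if $\{i\mid x\in L_i\}\in\Delta$ for every $x\in M$. The volume obstruction now reads:
\begin{itemize}
\item[(V)] There are weights $w_I\ge0$, $I\in\Delta$, with $\sum_I w_I=\Vol M$ and $\sum_{I\ni i}w_I>\Vol K_i$ for every $i$.
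\end{itemize}
The basic pattern is $\Delta_m=\{I\mid \#I\le m\}$, where $m\ge2$. The indicator vectors of its members have convex hull $\{x\in[0,1]^N\mid\sum x_i\le m\}$. Hence for $\Delta_m$ condition (V) means that $\sum_i\Vol K_i<m\Vol M$.

For each of our three groups $G$, let $\cI(G)$ be the space of $N$-tuples of isotopies $g_i^t$ in $G$ such that $g_i^0=\id$ and $(g_1^1(K_1),\dots,g_N^1(K_N))$ is admissible. We give it the $C^\infty$-topology.

\begin{thm}\label{t:2}
Let $\Delta$ be a pattern.
\begin{itemize}
\item[(i)] If {\rm (V)} fails, then $\cI(\Diff_\mu)$ and $\cI(\Ham)$ are empty.
\item[(ii)] If {\rm (V)} holds, then the inclusion $\cI(\Ham)\subset\cI(\Diff)$ is a weak homotopy equivalence. If moreover $\cI(\Diff)\ne\emptyset$, then $\cI(\Ham)$ has elements whose time-1-maps have arbitrarily small Hofer norm.
\end{itemize}
\end{thm}

Theorem~\ref{t:1} follows by taking $\Delta=\Delta_{N-1}$. Thus, once double points are tolerated, volume is the only trace of the symplectic structure in the intersection problem, even in families.

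For a non-empty open set $U\subset M$, let $\cov(U)$ be the least number of Hamiltonian images of $U$ that cover $M$. Let $\cov^{\rm sm}(U)$ be the corresponding number for $\Diff$.

\begin{cor}\label{c:1}
For every non-empty open set $U\subset M$,
\[
\max\{3,\cov(U)\}\,=\,\max\Bigl\{3,\ \cov^{\rm sm}(U),\ \Bigl\lfloor\frac{\Vol M}{\Vol U}\Bigr\rfloor+1\Bigr\}.
\]
\end{cor}

\begin{cor}\label{c:2}
For every $\eps>0$ there is an open set $U\subset M$ with $\cov(U)=3$ which is displaced by a Hamiltonian diffeomorphism of Hofer norm less than $\eps$.
\end{cor}

\noindent
{\bf Earlier work.}
The argument of~\cite{RS}, credited there to Gromov, colours small cubes and moves all cubes of one colour into a given set. It needs $2n+1$ colours. Further atlas numbers were computed in~\cite{MP}, and the contact analogue is studied in~\cite{CKS}. Katok's lemma~\cite{K} separates sets up to an error of small measure, and this can be done with small Hofer norm \cite[Lemma~5.1]{CP}. See~\cite{P} for an application of such moves to covers, and~\cite{SSVZ} for the size of the error in the nonsqueezing problem. The closest precedent we know for the role of the number three is due to Guth~\cite{Gu}: a $4$-ball of any size has a symplectic immersion into the standard cylinder without triple points.

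Our proof borrows three known devices. Lemma~\ref{l:squeeze} is an explicit instance of Gromov's flexibility of open symplectic submanifolds of codimension two~\cite{G2}. The commutator estimate in Lemma~\ref{l:plates} goes back to Eliashberg and Polterovich~\cite{EP}. The use of disjoint systems of gaps comes from the covers of Kolmogorov and Ostrand~\cite{Os}.

\medskip
Section~\ref{s:proof} reduces Theorem~\ref{t:2} to two propositions and proves the symplectic one. The other one is proved in Section~\ref{s:smooth}. Section~\ref{s:var} deals with covers and atlases, and Section~\ref{s:ex} with examples.

\section{Proof of Theorem~\ref{t:2}}\label{s:proof}

\noindent
Admissibility of compact sets $L_i$ means that $\bigcap_{i\in I}L_i=\emptyset$ for all $I\notin\Delta$. It therefore passes to small neighbourhoods.

To prove (i), let $(g_i(K_i))$ be admissible with $g_i\in\Diff_\mu$, and choose admissible open neighbourhoods $O_i$ of these sets. Since $M$ is connected, $\Vol O_i>\Vol K_i$. Hence the weights $w_I=\Vol\{x\mid \{i\mid x\in O_i\}=I\}$ satisfy (V).

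\medskip
For (ii) we need some terminology. Fix a Riemannian metric on $M$, and let $S$ be a closed disc of any dimension, possibly a point. A {\it family} $g$ consists of diffeomorphisms $g^{s,t}$ of $M$ which depend smoothly on $(s,t)\in S\times[0,1]$, with $g^{s,0}=\id$. We write $g^s=g^{s,1}$ and compose families pointwise.

A family is {\it volume preserving} or {\it Hamiltonian} if all isotopies $t\mapsto g^{s,t}$ are. It is {\it interior} if $g^{s,t}=\id$ for $s$ near $\partial S$. A Hamiltonian family is {\it $\eps$-small} if $\|g^{s,t}\|<\eps$ for all $s,t$. The families $g^{s,\lambda t}$, $\lambda\in[0,1]$, join the identity to $g$, and we call this homotopy {\it switching on} $g$.

A {\it moving set} is a compact set $L\subset S\times M$ none of whose slices $L^s$ is all of $M$. We write $L(r)$ for its closed $r$-neighbourhood in $S\times M$, and $gL$ for the moving set with slices $g^s(L^s)$. A tuple of moving sets is admissible if its slices are admissible for every $s$. In this case $(L_i(r))$ is admissible for small $r$. Finally, a tuple of families $(g_i)$ is {\it admissible for} $(L_i)$ if $(g_iL_i)$ is admissible.

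\begin{proposition}\label{p:ham}
Let $(L_i)$ be moving sets, and let $(g_i)$ be a tuple of interior volume preserving families which is admissible for $(L_i)$. For every $\eps>0$, it is homotopic through such tuples to a tuple of $\eps$-small Hamiltonian families.
\end{proposition}

\begin{proposition}\label{p:vol}
Assume {\rm (V)}. Let $(f_i)$ be a tuple of families which is admissible for $(S\times K_i)$ and volume preserving for $s$ near $\partial S$. Then it is homotopic to a tuple of volume preserving families, through admissible tuples and relative to a neighbourhood of $\partial S$.
\end{proposition}

These propositions imply (ii). Indeed, consider a map $(S,\partial S)\to(\cI(\Diff),\cI(\Ham))$. We collapse a collar of $\partial S$ and smooth the generating vector fields in $s$. The map is then a tuple of families $g_i$ which are Hamiltonian for $s$ near $\partial S$. By Proposition~\ref{p:vol} we may take them volume preserving. Put $\Phi_i^{s,t}=g_i^{s,\beta(s)t}$, where the cut-off function $\beta$ equals $1$ near $\partial S$ and is supported where the $g_i$ are Hamiltonian. Proposition~\ref{p:ham}, applied to the interior families $g_i\Phi_i^{-1}$ and the moving sets $\Phi_i(S\times K_i)$, deforms our map into $\cI(\Ham)$ relative to $\partial S$. If $S$ is a point we can take $\Phi_i=\id$, which gives the assertion on Hofer norms.

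\step{Idea of the proof of Proposition~\ref{p:ham}.}
Volume preserving maps are approximated by products of twists. In Darboux coordinates $(p,\theta,z)$, a twist rotates the angle $\theta$ at a speed depending on $p$ and $z$. A sawtooth Hamiltonian imitates a twist except near finitely many walls $\{\ell\}\times S^1\times C$, where $C$ is a small cube. A wall is a hypersurface, but it is close to a circle, so narrow gaps cut it into small plates. Plates can be squeezed towards points, and can therefore be removed from each of the other sets. If different sets use disjoint gaps, every point of a wall remains in at most one of them. Whatever the sawtooth does near the walls then produces double points at worst.

\step{Step 1. Removing points}
The number $\delta$ in the next lemma does not depend on how many points are removed.

\begin{lemma}\label{l:points}
For every moving set $L$ and every $r>0$ there is $\delta>0$ with the following property. Let $q_1,\dots,q_k\in M$ be distinct points, let $F\subset M$ be a finite set containing none of them, let $S_1,\dots,S_k\subset\Int S$ be compact sets of diameter less than $\delta$, and let $\eps>0$. Then there is an $\eps$-small interior Hamiltonian family $\chi$, supported in a compact subset of $M\setminus F$ of volume less than $\eps$, such that
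\[
\chi^{s,t}(L^s)\subset L(r)^s\ \text{ for all }s,t,\qquad q_a\notin\chi^s(L^s)\ \text{ for }s\in S_a .
\]
\end{lemma}

\begin{proof}
Let $(s_0,q_0)\in L$. Let $O$ be the component containing $q_0$ of the open $r/2$-neighbourhood of $L^{s_0}$ in $M$. If $O$ were contained in $L^{s_0}$, it would be open and closed, which is impossible since $L^{s_0}\ne M$. So there is a closed ball $O'\subset O\setminus L^{s_0}$. For a small open neighbourhood $S_0$ of $s_0$ we have
\[
S_0\times O\subset L(r),\qquad (S_0\times O')\cap L=\emptyset .
\]
The sets $S_0\times O$ cover $L$. Choose $\delta$ such that the $\delta$-ball about any point of $L$ lies in one of them.

If $S_a\times\{q_a\}$ misses $L$, put $q_a'=q_a$ and $\chi_a^t=\id$. Otherwise there are $S_0,O,O'$ as above with $S_a\subset S_0$ and $q_a\in O$, and we choose $q_a'\in O'$. These new points are taken distinct from each other, from the $q_b$ and from the points of $F$. Join $q_a'$ to $q_a$ by an embedded arc in $O$ which avoids $F$ and all $q_b,q_b'$ with $b\neq a$. There is a Hamiltonian vanishing on the arc whose flow $\chi_a^t$ carries $q_a'$ along the arc to $q_a$ in time $1$. We cut it off outside a thin neighbourhood of the arc, which makes both its oscillation and the volume of its support as small as we wish.

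Let $\beta_a\colon S\to[0,1]$ equal $1$ on $S_a$ and have support in $S_0\cap\Int S$ (with no condition involving $S_0$ in the first case). Put
\[
\chi^{s,t}=\chi_k^{\beta_k(s)t}\circ\dots\circ\chi_1^{\beta_1(s)t}.
\]
This map is supported in $L(r)^s$. For $s\in S_a$ we have $\chi^s(q_a')=q_a$, because the other factors fix both points. Since $q_a'\notin L^s$, the lemma follows.
\end{proof}

We shall use the lemma to remove compact sets $P_1,\dots,P_k$ with the following property.
\begin{itemize}
\item[$(*)$] For any neighbourhoods $B_a$ of the points $q_a$ there is an isotopy $\sigma^t$ of $M$, with $\sigma^0=\id$, which moves every point by less than $r$ and satisfies $\sigma^1(P_a)\subset B_a$ for all $a$.
\end{itemize}
Given $\chi$, we choose $B_a$ disjoint from $\chi^s(L^s)$ for all $s\in S_a$, which is possible by compactness. Let $\beta\colon S\to[0,1]$ equal $1$ on $\bigcup S_a$ and vanish near $\partial S$. Then the interior family $\psi^{s,t}=(\sigma^{\beta(s)t})^{-1}\circ\chi^{s,t}$ satisfies
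\begin{equation}\label{e:clear}
\psi^{s,t}(L^s)\subset L(2r)^s\ \text{ for all }s,t,\qquad \psi^s(L^s)\cap P_a=\emptyset\ \text{ for }s\in S_a .
\end{equation}

\step{Step 2. Squeezing plates}
We begin with a model in $\RR^{2n}$, whose coordinates are $x_1,y_1,\dots,x_n,y_n$.

\begin{lemma}\label{l:squeeze}
There is a constant $c_0>1$ such that, for every $\eta>0$ and every neighbourhood $B$ of $0$, a Hamiltonian isotopy supported in $(-\eta,\eta)\times(-c_0,c_0)^{2n-1}$ moves $\{0\}\times[-1,1]^{2n-1}$ into $B$.
\end{lemma}

\begin{proof}
Put $E_0=\{0\}\times[-1,1]^{2n-1}$ and $E_j=\{0\}^{2j}\times[-1,1]^{2n-2j}$ for $1\le j\le n$. It suffices to move $E_{j-1}$ into any given neighbourhood of $E_j$. Indeed, we can then choose the isotopies in the order $j=n,\dots,1$, each time using the preimage of $B$ under the maps already chosen. For $j=1$ we use a suitable multiple of the Hamiltonian $x_1y_1$, cut off outside a neighbourhood of $E_0$.

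Let $j\ge2$. The maps
\[
\iota_R\colon[-1,1]^2\to\mathbb C,\qquad \iota_R(x,y)=\sqrt{2(2+y)/R}\;e^{-iRx},\qquad R\ge1,
\]
are area preserving immersions, injective on each segment $\{x=\mathrm{const}\}$. Their images shrink to $0$ as $R\to\infty$, and $\iota_1$ is an embedding. Join the inclusion of the square to $\iota_1$ through area preserving embeddings, and choose $c_0$ such that these embeddings and all $\iota_R$ have image in $(-c_0,c_0)^2$. Following this path and then the maps $\iota_R$, we obtain a path $\iota^t$ that ends as close to $0$ as we wish.

For small $\kappa>0$ consider the maps
\[
(x,y)\,\mapsto\,(x_1,y_1,x_j+iy_j)=\bigl(0,\kappa x,\iota^t(x,y)\bigr).
\]
They are embeddings of the square into $\RR^4$, and they all induce the form $dx\wedge dy$. We precede them by the tilt from $\kappa=0$ to the chosen $\kappa$. The resulting isotopy extends to a Hamiltonian isotopy supported near its trace. To see this, note that the contraction of the symplectic form with the velocity pulls back to a closed, hence exact, form on the square. We extend a primitive to $\RR^4$ with the required normal derivatives and cut it off. Finally, we multiply this Hamiltonian by a cut-off function of the remaining variables which equals $1$ near the unit cube.
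\end{proof}

An {\it annular chart} is an open subset of $M$ identified with
\[
\bigl(J\times S^1\times Q,\ dp\wedge d\theta+\omega_0\bigr),
\]
where $J\subset\RR$ is an open interval and $Q$ is an open subset of $(\RR^{2n-2},\omega_0)$ with coordinates~$z$. A {\it $\delta$-plate} is a set $\{\ell\}\times A\times C$, where $A$ is a closed arc of length at most $\delta$ and $C$ is a closed coordinate cube of side $\delta$.

\begin{lemma}\label{l:plates}
Let $Z$ be a compact subset of an annular chart, and let $r>0$. If $\delta$ is small enough, then the following holds. For any pairwise disjoint $\delta$-plates $P_1,\dots,P_k$ meeting $Z$ and any $\eps>0$, there are distinct points $q_a$ for which $(*)$ holds with $\sigma^t$ Hamiltonian and $\|\sigma^t\|<\eps$.
\end{lemma}

\begin{proof}
Take tiny multiples of $\theta$, cut off in disjoint neighbourhoods of the plates. They generate an arbitrarily $C^1$-small isotopy $\sigma_1^t$ which translates the plates to pairwise distinct levels $p=\ell_a$. Let $q_a$ be the centre of the translate of $P_a$.

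Let $W_a$ be the open box centred at $q_a$ with side $2\eta$ in the direction of $p$ and side $2c_0\delta$ in all other directions. If $\delta$ and then $\eta$ are small, these boxes lie in the chart, have diameter less than $r/2$, and are pairwise disjoint. Let $W_a'\subset W_a$ be the concentric box with sides $2\eta'$ and $c_0\delta$, where $\eta'\ll\eta$. Translation by $2\eta'$ in the direction of $p$, cut off inside the boxes $W_a$, gives $\vartheta\in\Ham$ with $\|\vartheta\|=O(\eta')$ which displaces $W'=\bigcup W_a'$.

Given the $B_a$, a rescaling of Lemma~\ref{l:squeeze} yields a Hamiltonian isotopy $\rho^t$, supported in $W'$, which moves $\sigma_1^1(P_a)$ into $B_a$ for all $a$. The commutator
\[
\sigma_2^t=\rho^t\circ\vartheta\circ(\rho^t)^{-1}\circ\vartheta^{-1}
\]
agrees with $\rho^t$ on $W'$ and is supported in $\bigcup W_a$. Since Hofer's norm is conjugation invariant, $\|\sigma_2^t\|\le2\|\vartheta\|$. We take $\sigma^t=\sigma_2^t\circ\sigma_1^t$.
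\end{proof}

\step{Step 3. Decomposition into twists}
A {\it twist field} is a vector field $u(z)v(p)\,\partial_\theta$ in an annular chart, where $u$ and $v$ have compact support. A {\it twist} is the family generated by $u(s,z)v(p)\,\partial_\theta$, where now $u$ has compact support in $\Int S\times Q$. Twists are interior and volume preserving.

\begin{lemma}\label{l:dense}
Every interior volume preserving family $g$ is homotopic to a finite product of twists, through interior volume preserving families $g_\lambda$ for which all $g_\lambda^s$ are as $C^0$-close to $g^s$ as we wish.
\end{lemma}

\begin{proof}
We first show that every divergence free vector field $Y$ is a uniform limit of finite sums of twist fields. By the isotropic neighbourhood theorem, every embedded circle is the core of an annular chart. For a twist field in this chart, the contraction with $\mu$ is Poincar\'e dual to $\pm\int u\int v$ times the circle. After subtracting such fields we can thus assume that $\iota_Y\mu$ is exact. Using a partition of unity, we can further assume that it has a primitive supported in a Darboux chart.

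This primitive is the contraction of $\mu$ with a bivector field. The bivectors $e\wedge e'$ with $\omega(e,e')=1$ span $\Lambda^2\RR^{2n}$. Hence $Y$ is a finite sum of fields each of which, in suitable linear symplectic coordinates $(x,y,z)$, has the form
\[
f_x\,\partial_y-f_y\,\partial_x
\]
for a compactly supported function $f(x,y,z)$. Convolve $f$ with a narrow mollifier $\varphi(p)u(z)$, where $p=(x^2+y^2)/2$ and $\varphi$ is constant near $0$, and pass to Riemann sums. This approximates $f$ in $C^1$ by linear combinations of translates of $\varphi u$. The field belonging to $\varphi u$ is the twist field $u(z)\varphi'(p)\,\partial_\theta$ in polar coordinates, which proves the claim.

Now let $Y^{s,t}$ generate $g$. By the claim and a partition of unity in $(s,t)$, it is uniformly close to a field
\[
Y'=\sum_{l=1}^k c_l(s,t)\,Z_l ,
\]
where the $Z_l$ are twist fields and the $c_l$ vanish near $\partial S$. By Gronwall's lemma, the flows of all convex combinations of $Y$ and $Y'$ are close to $g$.

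Divide $[0,1]$ into $R$ equal intervals, and the $j$-th of these into $k$ equal intervals $I_{jl}$. Let $b_{jl}$ be a bump function supported in $I_{jl}$, with values in $[0,2k]$ and integral $1/R$. Put
\[
Y''=\sum_{j,l}b_{jl}(t)\,c_l(s,j/R)\,Z_l .
\]
As $R\to\infty$, the fields $Y''$ stay bounded in $C^2(M)$, and $\int_0^t(Y''-Y')\to0$ in $C^1(M)$, uniformly in $s$ and $t$. So the flows of all convex combinations of $Y'$ and $Y''$ converge uniformly to the flow of $Y'$. The flow of $Y''$ is a product of twists, each run with its own reparametrization of time. Deforming these reparametrizations linearly to the identity does not change the time-1-map.
\end{proof}

\step{Step 4. Trading a twist for Hamiltonian maps}
The next lemma is the core of the proof.

\begin{lemma}\label{l:twist}
Let $(L_1,\dots,L_N)$ be an admissible tuple of moving sets, let $\tau$ be a twist, and let $\eps>0$. Then $(\tau,\id,\dots,\id)$ is homotopic to a tuple of $\eps$-small Hamiltonian families, through tuples of interior volume preserving families which are admissible for $(\tau^{-1}L_1,L_2,\dots,L_N)$.
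\end{lemma}

\begin{proof}
Let $\tau$ be generated by $u(s,z)v(p)\,\partial_\theta$, and choose $r$ such that $(L_i(2r))$ is admissible. Let $J_0\subset J$ be a compact interval containing $\supp v$ in its interior, and let $Z$ be the product of $J_0\times S^1$ with the projection of $\supp u$ to $Q$. Take $\delta$ so small that Lemma~\ref{l:points} applies to $L_2,\dots,L_N$ and $r$, and Lemma~\ref{l:plates} to $Z$ and $r$. By a partition of unity, write $u$ as a finite sum of non-zero functions,
\[
u=\sum_b u_b,\qquad \supp u_b\subset S_b\times\Int C_b .
\]
Here $S_b\subset\Int S$ is compact of diameter less than $\delta$, and $C_b\subset Q$ is a closed cube of side $\delta$.

\smallskip
{\it The sawtooth.}
Let $\eta>0$. Choose {\it pairwise disjoint} finite sets $\Lambda_b\subset J_0$, each with $\supp v\subset(\min\Lambda_b,\max\Lambda_b)$, and so fine that the integral of $|v|$ between consecutive points is less than $\eta$. For every $\kappa>0$ there are smooth functions $h_b$ supported in $J_0$ with
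\[
|h_b|\le\eta,\qquad h_b'(p)=v(p)\ \text{ whenever }\dist(p,\Lambda_b)\ge\kappa .
\]
To obtain $h_b$, integrate $v$ starting afresh at each point of $\Lambda_b$, and cut off near $\Lambda_b$. Put
\[
H^s(p,z)=\sum_b u_b(s,z)\,h_b(p).
\]
For $\lambda\in[0,1]$ let $\tau_\lambda$ be the interior volume preserving family generated by $(1-\lambda)\,uv\,\partial_\theta+\lambda X_{H^s}$. Then $\tau_0=\tau$, and $\tau_1$ is Hamiltonian. Along an orbit of $\tau_\lambda$,
\begin{equation}\label{e:ode}
\dot p=0,\qquad |\dot z|\le C\eta,\qquad
\dot\theta=uv+\lambda\sum_b u_b\,(h_b'-v),
\end{equation}
where $C$ depends only on the functions $u_b$.

If the last sum vanishes along the orbit of $x$, then $\tau_\lambda^s(x)$ is at distance $O(\eta)$ from $\tau^s(x)$, uniformly in $\kappa$. If it does not, then for some $b$ we have $\dist(p,\Lambda_b)<\kappa$, and $(s,z)\in\supp u_b$ at some time. For small $\eta$ this forces $z\in C_b$ at time $1$. We can therefore fix $\eta$ and the sets $\Lambda_b$ such that, {\it for every} $\kappa$, the family $\tau_1$ is $\eps$-small and for all $\lambda,s,x$,
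\begin{equation}\label{e:alt}
\dist\bigl(\tau_\lambda^s(x),\tau^s(x)\bigr)<r\qquad\text{or}\qquad\bigl(s,\tau_\lambda^s(x)\bigr)\in\Sigma_\kappa .
\end{equation}
Here
\[
\Sigma_\kappa=\bigcup_b\, S_b\times\{p\mid\dist(p,\Lambda_b)\le\kappa\}\times S^1\times C_b .
\]
We shall choose $\kappa$ last.

\smallskip
{\it Clearing the walls $\Sigma_0$.}
Choose pairwise disjoint open sets $G_2,\dots,G_N\subset S^1$ such that each $S^1\setminus G_j$ is a finite union of disjoint closed arcs of length at most $\delta$. Fix $j\ge2$. The sets
\[
\{\ell\}\times A\times C_b,\qquad \ell\in\Lambda_b,\quad A\text{ a component of }S^1\setminus G_j,
\]
are $\delta$-plates meeting $Z$. They are pairwise disjoint because the $\Lambda_b$ are. We assign to such a plate the parameter set $S_b$. Lemmas~\ref{l:points} and~\ref{l:plates} and \eqref{e:clear} give an $\eps$-small interior Hamiltonian family $\psi_j$ such that $\psi_j^{s,t}(L_j^s)\subset L_j(2r)^s$, and such that $\psi_jL_j$ meets $\Sigma_0$ only at points with $\theta\in G_j$.

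As the $G_j$ are disjoint, no point of $\Sigma_0$ lies in two of the compact sets $\psi_2L_2,\dots,\psi_NL_N$. We now fix $\kappa$ so small that the same is true of $\Sigma_\kappa$.

\smallskip
{\it The homotopy.}
First switch on $\psi_2,\dots,\psi_N$. The $i$-th set stays in $L_i(2r)$, so admissibility is preserved. Then deform $\tau$ to $\tau_1$ through the $\tau_\lambda$. By \eqref{e:alt},
\[
\tau_\lambda\tau^{-1}L_1\,\subset\, L_1(2r)\cup\Sigma_\kappa .
\]
Outside $\Sigma_\kappa$, the $i$-th set thus still lies in $L_i(2r)$ for every $i$. A point of $\Sigma_\kappa$ lies in at most two of the $N$ sets, which $\Delta$ allows. The homotopy ends at $(\tau_1,\psi_2,\dots,\psi_N)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:ham}]
Admissibility is a $C^0$-open condition. By Lemma~\ref{l:dense} we may thus assume that $g_i=\Phi_iT_i$, where $T_i$ is a product of twists and $\Phi_i$ is an $\eps'$-small interior Hamiltonian family. Initially $\Phi_i=\id$, and $\eps'>0$ is at our disposal.

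Suppose that some $T_i$ contains a twist, say $T_1=\tau T_1'$. Composing all $g_i$ on the left with one and the same family does not affect admissibility. Switching on $\Phi_1^{-1}$ therefore leads to the tuple
\[
\bigl(\tau T_1',\ \Phi_1^{-1}\Phi_2T_2,\ \dots,\ \Phi_1^{-1}\Phi_NT_N\bigr).
\]
Apply Lemma~\ref{l:twist}, with $\eps'$, to the images of the $L_i$ under these families, and compose the resulting homotopy on the right with $(T_1',\Phi_1^{-1}\Phi_2T_2,\dots,\Phi_1^{-1}\Phi_NT_N)$. We arrive at a tuple of the original form, with one twist less and with $\eps'$ replaced by $3\eps'$. The total number of twists is fixed before $\eps'$ is chosen, so the proposition follows by induction.
\end{proof}

\begin{proof}[Remark]\renewcommand{\qedsymbol}{}
The assumption $n\ge2$ was not used in Steps 1 to 4. Statements (i), (ii) and (iii) of Theorem~\ref{t:1} are hence also equivalent on surfaces.
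\end{proof}

\section{Proof of Proposition~\ref{p:vol}}\label{s:smooth}

\noindent
The plan is to make every permitted kind of overlap actually occur, and then to place the right amount of volume in each overlap. We use Moser's method~\cite{Mo} with primitives chosen by a fixed continuous linear operator. It then depends smoothly on parameters, and gives the identity wherever the two volume forms agree on all of $M$.

\step{Step 1. Chambers}
Choose compact domains $D_i\ne M$ with smooth boundary and $K_i\subset\Int D_i$. We take them so close to the $K_i$ that they satisfy (V) and that $(f_i)$ is admissible for $(S\times D_i)$. The finitely many components of $M\setminus\partial D_i$ are the {\it chambers} of $D_i$.

\begin{lemma}\label{l:moser}
There is $\eta>0$ with the following property. Let $\nu_s$, $s\in S$, be a smooth family of volume forms of total volume $\Vol M$, equal to $\mu$ for $s$ near $\partial S$. Assume that $|\nu_s(V)-\mu(V)|<\eta$ for all chambers $V$ of $D_i$. Then there is an interior family $h$ with $h^{s,t}(K_i)\subset D_i$ and $(h^s)_*\mu=\nu_s$.
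\end{lemma}

\begin{proof}
Fix a top degree form $\Omega_V$ of integral $1$ supported in each chamber $V$, and put
\[
\mu_s=\mu+\sum_V\bigl(\nu_s(V)-\mu(V)\bigr)\,\Omega_V .
\]
For small $\eta$ this form is $C^\infty$-close to $\mu$, so the Moser isotopy from $\mu$ to $\mu_s$ keeps $K_i$ inside $D_i$. The form $\nu_s-\mu_s$ has integral zero over each chamber. Its class in $H^{2n}(M,\partial D_i;\RR)$ therefore vanishes, and it has a primitive whose pull-back to $\partial D_i$ is zero. The corresponding Moser vector field is tangent to $\partial D_i$, so the isotopy from $\mu_s$ to $\nu_s$ preserves $D_i$. We compose the two isotopies.
\end{proof}

Fix an $\eta$ that works for all $i$. A {\it type} is a tuple $\alpha=(V_1,\dots,V_N)$, where $V_i$ is a chamber of $D_i$, such that
\[
I(\alpha):=\{i\mid V_i\subset D_i\}\in\Delta .
\]
There are weights $w_\alpha\ge0$ on the types such that
\begin{equation}\label{e:marg}
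\sum_{\alpha:\,V_i=V}w_\alpha=\mu(V)\qquad\text{for every $i$ and every chamber $V$ of $D_i$.}
\end{equation}
Indeed, (V) provides a random set $I\in\Delta$ which contains $i$ with probability at least $\Vol D_i/\Vol M$. Deleting each index with a suitable probability, we achieve equality. Given $I$, choose $V_i$ with probability proportional to volume, among the chambers inside $D_i$ if $i\in I$ and among those outside if $i\notin I$. Let $w_\alpha$ be $\Vol M$ times the probability of~$\alpha$.

\step{Step 2. Realizing all types}
Let $S'\subset\Int S$ be a compact set outside of which the families $f_i$ are volume preserving.

\begin{lemma}\label{l:types}
There are interior families $\xi_i$, supported in a fixed subset of $M$ of volume less than $\eta$, such that
\begin{itemize}
\item[(a)] the tuple $\bigl(\xi_i^{s,t}f_i^s(D_i)\bigr)$ is admissible for all $s,t$;
\item[(b)] $\bigcap_i\xi_i^sf_i^s(V_i)\ne\emptyset$ for every $s\in S'$ and every type $(V_1,\dots,V_N)$.
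\end{itemize}
\end{lemma}

\begin{proof}
Put $L_i=f_i(S\times D_i)$. Choose $r$ such that $(L_i(2r))$ is admissible, and $\delta$ such that Lemma~\ref{l:points} applies to all $L_i$. Take finitely many compact sets $S_b\subset\Int S$ of diameter less than $\delta$ whose interiors cover $S'$. We take them so small that $\bigcap_{s\in S_b}f_i^s(V)$ has non-empty interior for all $i$, $b$ and all chambers $V$ of $D_i$. Choose functions $\beta_b\colon S\to[0,1]$ supported in $S_b$ such that at each point of $S'$ one of them equals $1$.

For each pair $e=(\alpha,b)$ with $\alpha=(V_1,\dots,V_N)$, choose a {\it star} $\Gamma_e$. It consists of a centre $o_e$ and of $N$ embedded arcs $\gamma_{e,i}$ from $o_e$ to points
\[
q_{e,i}\in\bigcap_{s\in S_b}f_i^s(V_i).
\]
The arcs are distinct rays in a chart around $o_e$ and are otherwise disjoint. Since $\dim M\ge3$, the stars can be taken pairwise disjoint. Let $\Gamma$ be their union.

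\smallskip
{\it Clearing the stars.}
Choose pairwise disjoint subsets $G_1,\dots,G_N$ of $\Gamma$, each a finite union of relatively open subarcs missing the centres. We require that $q_{e,i}\in G_i$, and that the components of $\Gamma\setminus G_i$ are arcs or straight stars of diameter less than $r/2$. Such a component can be shrunk towards one of its points by a smooth isotopy supported in any given neighbourhood of it. So the components of $\Gamma\setminus G_i$ satisfy $(*)$, with isotopies whose supports have arbitrarily small volume and miss the points $q_{e,i}$.

Assign the parameter set $S_b$ to the components lying in $\Gamma_{(\alpha,b)}$. Lemma~\ref{l:points} and \eqref{e:clear} give interior families $\psi_i$ with supports of small volume which fix the points $q_{e,i}$ and remove these components from $L_i$. Switching them on preserves admissibility. We replace $L_i$ by $\psi_iL_i$. Then for each $e=(\alpha,b)$ and all $s\in S_b$:
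\begin{itemize}
\item[$(\dagger)$] The centre $o_e$ lies in none of the sets $L_i^s$, and no point of the arcs $\gamma_{e,j}$ lies in two of them.
\end{itemize}

\smallskip
{\it Sliding along the arcs.}
Fix disjoint neighbourhoods of the stars of small total volume. We work in one of them and drop $e$ from the notation. We construct isotopies, independent of $s$, the $i$-th of which is applied to $L_i$ and brings $q_i$ to $o$. They will preserve admissibility at all times for all $s\in S_b$.

By $(\dagger)$ and compactness, there is an open ball $B$ about $o$ which misses all $L_i^s$, and a neighbourhood $T$ of the arcs in which no point lies in two of the $L_i^s$. Let $i\notin I(\alpha)$. Slide $q_i$ along $\gamma_i$ to $o$, by an isotopy supported in $T$ and so close to $\gamma_i$ that its support meets the other arcs only in $B$. Each point of the support lies in at most two sets at any time, so admissibility is preserved.

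Afterwards $(\dagger)$ holds again for the arcs not yet used. Indeed, nothing has changed on them outside $B$, only the $i$-th set has entered $B$, and $o$ is not in the $i$-th set because $q_i$ was not. With a new $B$ and $T$ each time, we can thus treat all $i\notin I(\alpha)$ in turn.

Finally, slide all $q_i$ with $i\in I(\alpha)$ to $o$ simultaneously, by isotopies supported in the current $T$ whose supports overlap only in the current $B$. In $B$ only indices from $I(\alpha)\in\Delta$ occur. A point of a support outside $B$ lies in at most two sets. So admissibility is again preserved.

We concatenate these moves to isotopies parametrized by $[0,1]$, and at the parameter $s$ we run them up to time $\beta_b(s)$. We do this for all stars at once, which is possible since their neighbourhoods are disjoint. Let $\xi_i$ be $\psi_i$ followed by these isotopies. Then (a) holds. If $\beta_b(s)=1$, then $o_{(\alpha,b)}\in\xi_i^sf_i^s(V_i)$ for all $i$, which gives (b).
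\end{proof}

\step{Step 3. Distributing the volume}
Put $f_i'=\xi_if_i$. For $s\in S$ consider the volume forms $\nu$ of total volume $\Vol M$ with
\begin{equation}\label{e:nu}
\bigl|\nu\bigl(f_i'^{\,s}(V)\bigr)-\mu(V)\bigr|<\eta\qquad\text{for every $i$ and every chamber $V$ of $D_i$.}
\end{equation}
If $s\notin S'$, then $\mu$ is such a form, because $f_i^s$ preserves $\mu$ and the support of $\xi_i$ has volume less than $\eta$. If $s\in S'$, then the open sets $\bigcap_if_i'^{\,s}(V_i)$ belonging to the different types are non-empty and disjoint. By \eqref{e:marg}, any volume form giving them masses close enough to $w_\alpha$ satisfies \eqref{e:nu}. Condition \eqref{e:nu} is convex in $\nu$ and open in $s$. A partition of unity therefore yields a smooth family of solutions $\nu_s$ with $\nu_s=\mu$ near $\partial S$.

Lemma~\ref{l:moser} gives interior families $h_i$ with $h_i^{s,t}(K_i)\subset D_i$ and $(h_i^s)_*\mu=(f_i'^{\,s})^*\nu_s$. Moser's method gives an interior family $\zeta$ with $(\zeta^s)_*\nu_s=\mu$. Put
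\[
g_i=\zeta\,\xi_i\,f_i\,h_i .
\]
Switching on first the $\xi_i$, then the $h_i$, and then $\zeta$, we obtain a homotopy from $(f_i)$ to $(g_i)$ which is admissible for $(S\times K_i)$. The maps $g_i^s$ preserve $\mu$.

It remains to correct the maps $g_i^{s,t}$ at intermediate times. We compose $g_i^{s,t}$ on the right with the Moser isotopy from $\mu$ to $(g_i^{s,t})^*\mu$. This changes nothing for $t\in\{0,1\}$ or for $s$ near $\partial S$, and it ends at volume preserving families. This proves Proposition~\ref{p:vol}, and with it Theorems~\ref{t:1} and~\ref{t:2}. \qed

\section{Variations: covers and atlases}\label{s:var}

\begin{proof}[Proof of Corollary~\ref{c:1}]
We may assume that $U\ne M$. Apply Theorem~\ref{t:1} with $K_i=M\setminus U$. For $N\ge3$ it says that $N\ge\cov(U)$ if and only if $N\ge\cov^{\rm sm}(U)$ and $N\Vol U>\Vol M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:2}]
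By Vitali's theorem there are finitely many disjoint closed Darboux balls of capacity less than $\eps$ which fill more than $\frac45$ of the volume of $M$. In each ball, cut off the Hamiltonian $\frac\pi2|z_1|^2$ near the boundary. Its time-1-map sends $z_1$ to $-z_1$ on a slightly smaller ball, and so displaces a compact subset of the half ball $\{x_1>0\}$ of almost half the volume. Together these maps form $\vartheta\in\Ham$ with $\|\vartheta\|\le\eps/2$, which displaces a compact subset $C$ of the balls with $\Vol C>\frac13\Vol M$.

Next, triangulate $M$ smoothly, and split $\{0,\dots,2n\}$ into three non-empty sets of at most $n$ elements each. Let $P_1,P_2,P_3$ be the full subcomplexes of the barycentric subdivision spanned by the barycentres of the simplices with dimensions in these sets. Then $P=P_1\cup P_2\cup P_3$ has dimension less than $n$. The second derived neighbourhoods of the $P_i$ cover $M$. They are regular neighbourhoods, and so can be moved into any neighbourhood of $P_i$ by a smooth ambient isotopy~\cite{H}. Hence $\cov^{\rm sm}(U)\le3$ for every neighbourhood $U$ of $P$.

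After a smooth isotopy, $P$ misses the balls. Hamiltonian vector fields span all tangent spaces, and $2\dim P<2n$. By Sard's theorem, an arbitrarily small Hamiltonian perturbation of $\vartheta$ therefore displaces $P$. It then displaces $C\cup P$, and hence an open neighbourhood $U$ of $C\cup P$. Since $\frac13\Vol M<\Vol U\le\frac12\Vol M$, we have $\cov(U)\ge3$, and Corollary~\ref{c:1} gives $\cov(U)=3$.
\end{proof}

We now specialize to the setting of~\cite{RS}. Let $\B(M)$ be the least number of smooth open balls covering $M$. Since $[\omega]^n\ne0$, we have $\B(M)\ge n+1\ge3$. A cover by open balls can be shrunk to a cover by closed discs, and a closed disc can be isotoped into any non-empty open set. Hence $\cov^{\rm sm}(U)\le\B(M)$ for all $U$, with equality if $U$ is diffeomorphic to a ball. For such a $U$, whatever its symplectic shape, Corollary~\ref{c:1} becomes
\begin{equation}\label{e:ball}
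\cov(U)=\max\bigl\{\B(M),\ \lfloor\Vol M/\Vol U\rfloor+1\bigr\}.
\end{equation}

By \cite[Proposition~3.8]{RS}, there is a symplectic image $U$ of a bounded domain in $\RR^{2n}$ which is diffeomorphic to a ball, is displaced by an autonomous Hamiltonian diffeomorphism, and has volume arbitrarily close to $\frac12\Vol M$. For this $U$, formula \eqref{e:ball} gives $\cov(U)=\B(M)$. So the invariants $\operatorname{S}(M,\omega)$ and $\operatorname{S_{dis}}(M,\omega)$ of~\cite{RS}, which count ball-like charts and displaceable ball-like charts, both equal $\B(M)$. If instead $U$ is a Darboux ball of almost maximal volume, \eqref{e:ball} shows that the lower bound $\lambda(M,\omega)$ of~\cite{RS} is attained by an atlas of equal balls.

\section{Examples}\label{s:ex}

\noindent
{\bf 1. Tubular neighbourhoods.}
Let $K_i$ be closed tubular neighbourhoods of closed submanifolds of codimensions $d_i$, and assume that $\sum_{i\in I}d_i>2n$ for all $I\notin\Delta$. By general position $\cI(\Diff)\ne\emptyset$, so (V) is the only obstruction. A ball is a tubular neighbourhood of a point, and this proves the claim in example 1) of the introduction.

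Likewise, tubular neighbourhoods of any number of Lagrangian submanifolds can be arranged without triple points if and only if their total volume is less than $2\Vol M$. Consider for instance a tubular neighbourhood $K$ of $\RP^n\subset\CP^n$. Two Hamiltonian images of $K$ always meet~\cite{Oh}. Three of them are forced to have a common point exactly when $\Vol K\ge\frac23\Vol\CP^n$.

\medskip\noindent
{\bf 2. Confining an intersection.}
Suppose that $K_1$ and $K_2$ can be made disjoint by a smooth isotopy, and that $\Vol K_1+\Vol K_2\le\Vol M$. Let $O\ne M$ be any non-empty open set. Apply Theorem~\ref{t:1} with $K_3=M\setminus O$, and compose all three maps with $\phi_3^{-1}$. We obtain arbitrarily Hofer small $\phi_1,\phi_2\in\Ham$ with
\[
\phi_1(K_1)\cap\phi_2(K_2)\subset O .
\]
An intersection which exists for purely symplectic reasons can thus be confined to any prescribed open set.

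\medskip\noindent
{\bf 3. Covers by arbitrary sets.}
Let $U_1,\dots,U_N$ be non-empty open sets with $N\ge\B(M)$. By the remark on discs in Section~\ref{s:var}, the smooth covering problem is solvable. Hamiltonian images of the $U_i$ therefore cover $M$ as soon as $\sum_i\Vol U_i>\Vol M$. If $M$ is simply connected, then $\B(M)=n+1$ by \cite[Proposition~1]{RS}. For example, any three non-empty open subsets of a simply connected closed symplectic $4$-manifold whose total volume exceeds that of the manifold can be moved so as to cover it.

\medskip\noindent
{\bf 4. Paths of configurations.}
Let $(\phi_i)$ and $(\phi_i')$ be tuples in $\Ham$ which both bring $(K_i)$ into admissible position. Suppose that they are joined by a path in $\Diff^N$ along which the position stays admissible, and that this path is homotopic, with fixed ends, to a path in $\Ham^N$. Condition (V) holds by Theorem~\ref{t:2}\,(i), and by (ii) the map $\pi_0\,\cI(\Ham)\to\pi_0\,\cI(\Diff)$ is injective. Hence the two tuples are joined by a Hamiltonian path along which the position stays admissible. In this sense the symplectic camel has no analogue for triple intersections.

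\end{document}
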